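# Optimal Sampling from the Hardcore Model Below the Non-Backtracking Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anari, Jain, Koehler, Pham, and Vuong showed that a variant of Glauber dynamics samples from the hardcore model in $O(n\log n)$ steps when the fugacity is below the uniqueness threshold of the maximum degree. We replace the maximum degree by an average notion of branching, the spectral radius of the non-backtracking matrix. Suppose this radius is at most a fixed $d\ge2$ and the fugacity is bounded away from the threshold of the $d$-ary tree. Then a degree-weighted Glauber dynamics mixes in $O(n\log n)$ steps and the standard dynamics has relaxation time $O(n)$, however large the degrees are. When the maximum degree is $O(d)$, the standard dynamics mixes in $O(n\log n)$ steps uniformly in $d$, which recovers the earlier results. At fixed fugacity, our mixing bounds also hold for pointwise relative error. As an application, we sample from the hardcore model on $G(n,d/n)$ in time $O(n\log n)$ up to the tree threshold.

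## 1 Introduction

The hardcore model on an $n$-vertex graph $G=(V,E)$ with fugacity $\lambda>0$ is the distribution $\mu(\sigma)\propto\lambda^{|\sigma|}$ on independent sets. Glauber dynamics samples from it by repeatedly choosing a uniform vertex and resampling its spin given the others. On graphs of maximum degree $\Delta$, the problem has a phase transition at $\lambda_c(\Delta-1)$, where
$$\lambda_c(d)=\frac{d^d}{(d-1)^{d+1}}$$
is the uniqueness threshold of the $d$-ary tree [Wei06, SS14].

For $\lambda\le(1-\delta)\lambda_c(\Delta-1)$, spectral independence [ALO20] led to $O(n\log n)$ mixing at bounded degree [CLV21]. The main theorem of Anari, Jain, Koehler, Pham, and Vuong [AJKPV21] removed the dependence on $\Delta$ for a *balanced* Glauber dynamics. The same bound was then proved for the standard chain [CE22, CFYZ22].

The hypothesis of these theorems is fragile: one vertex of large degree lowers the admissible fugacity everywhere. On $G(n,d/n)$ they say nothing about any constant fugacity. Yet correlations are known to decay under conditions on average branching [SSŠY17]. We show that optimal mixing also holds under such a condition.

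### 1.1 Our results

A walk is *non-backtracking* if it never immediately reverses a step. Let $\rho(G)$ be the spectral radius of the non-backtracking matrix, that is, the exponential growth rate of the number of these walks. It is at most $\Delta-1$ and at most the adjacency spectral radius, and it vanishes on forests. Our hypothesis is
$$d\ge\max\{2,\rho(G)\},\qquad \lambda\le(1-\delta)\lambda_c(d),\qquad \delta\in(0,1).\tag{H}$$
Throughout, $C$ denotes a constant, varying from line to line, that depends only on $\delta$ and an upper bound on
$$\kappa=\min\{d,\ \Delta/d\}.$$
For fixed $d$, it is therefore independent of the degrees. For $d=\Delta-1$, it depends on $\delta$ alone.

**Optimal mixing.** The *degree-weighted Glauber dynamics* updates $v$ with probability proportional to $w_v=1+\deg(v)/d$. Let $0<\epsilon\le1/2$.

**Theorem 1.** Under (H), the degree-weighted dynamics is within total variation distance $\epsilon$ of $\mu$ after $Cn\log(n/\epsilon)$ steps, from any start.

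**Theorem 2.** Under (H), the standard Glauber dynamics has relaxation time at most $Cn$ and $\epsilon$-mixing time at most $C(1+\Delta/d)\,n\log(n/\epsilon)$.

The case $d=\Delta-1$ gives the hardcore mixing bounds of [AJKPV21, CE22, CFYZ22]. For integer $d$ the threshold is sharp, because $(d+1)$-regular graphs have $\rho=d$ and can mix exponentially slowly above $\lambda_c(d)$ [MWW09]. The order $n\log n$ is needed already on edgeless graphs.

**Pointwise convergence.** The next theorem strengthens the conclusion, including when $d=\Delta-1$.

**Theorem 3.** Under (H), the transition matrix $P$ of the degree-weighted dynamics satisfies $|P^t(\sigma,\tau)/\mu(\tau)-1|\le\epsilon$ for all states $\sigma,\tau$ and all $t\ge Cn\log(20n/(\lambda\epsilon))$. The same holds for the standard dynamics after multiplying this time by $1+\Delta/d$.

**Sparse random graphs.**

**Corollary 4.** Fix $d\ge2$ and $\lambda<\lambda_c(d)$. With high probability over $G\sim G(n,d/n)$, one can sample within distance $\epsilon$ of $\mu$ in expected time $O(n\log(n/\epsilon))$. The standard dynamics has relaxation time $O(n)$ and mixing time $O(n\log^2n/\log\log n)$.

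The best earlier bound we know for the standard dynamics in this range is $n^{1+O(1/\log\log n)}$ [EF23].

**Remark.** We do not prove that the dependence on $\kappa$ can be removed, or that the standard chain mixes in $O(n\log n)$ steps when $\Delta/d$ is unbounded. We also make no attempt to optimize the dependence on $\delta$.

### 1.2 Techniques

**An order on the vertices.** Under (H), the total influence of a vertex can be unbounded, even on trees. We order the vertices by their non-backtracking Green function and reveal spins from the top down. The influence of a revealed vertex then travels only through lower vertices. A given vertex is reached by at most $2d^\ell$ such walks of length $\ell$, and this yields an $\ell_2$ bound on influences.

**Small marginals.** A vertex of large degree can have an exponentially small marginal, which conditioning may increase enormously. We control this through the fact that a ball of fixed radius contains a bounded number of independent cycles.

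**Weighted tensorization.** These estimates give entropic independence. Localization along decreasing fugacities [CFYZ21, CE22] then reduces the problem to small fugacity, where a direct recursion works. The outcome is an entropy inequality with weights $w_v$.

### 1.3 Further related work

We use Weitz's tree [Wei06], its influence expansion [CLV20], and the contraction inequality of [SSŠY17]. Hayes [Hay06] and Efthymiou [Eft22, Eft24] obtained mixing from spectral conditions. Hayes's range is smaller by a constant factor, and Efthymiou's bounds depend on the maximum degree.

On arbitrary trees, linear relaxation time is known [EHŠV23], up to $\lambda<e^2$ [CYYZ25]. For $G(n,d/n)$, see also [BGGŠ22]; Schiller [Sch26] treats fugacities beyond uniqueness there. The log-Sobolev criterion of [MY26] loses a factor $\log n$ and depends on the smallest marginal. For behavior near $\lambda_c(\Delta-1)$, see [CCYZ25, JLY26].

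### 1.4 Organization

Section 3 constructs the order, and Section 4 proves spectral and entropic independence. Section 5 derives tensorization, and Section 6 proves the results above. Two numerical lemmas are proved in Appendix A.

## 2 Preliminaries

Increasing $d$ slightly and halving $\delta$, we may assume $\rho(G)<d$. Through Section 5 we allow vertex-dependent fugacities $0<\lambda_v\le(1-\delta)\lambda_c(d)$. Note that $\lambda_c(d)\le\min\{4,8/d\}$. The hypotheses are inherited by induced subgraphs and by smaller fugacities.

### 2.1 Marginals and entropy

We identify independent sets with their indicator vectors. For $H\subseteq V$, let $\mu_H$ be the model on $G[H]$ and let $p_v^H=\mu_H(\sigma_v=1)$, which is $0$ if $v\notin H$. Write $p_v=p_v^V$. Conditioning $\mu_H$ on $S$ being empty gives $\mu_{H-S}$. All marginals are at most $4/5$, so
$$p_u^{H-z}\le5p_u^H.\tag{1}$$

Let $\psi(a,b)=a\log(a/b)-a+b$, so that $\operatorname{Ent}f=\min_z\mathbb E\,\psi(f,z)$. Put $\operatorname{Ent}_vf=\mathbb E[\operatorname{Ent}(f\mid\sigma_{V-v})]$, and define $\operatorname{Var}_v$ likewise. We use the variational inequality for relative entropy:
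$$\mathbb E_\nu F\le D(\nu\|\mu)+\log\mathbb E_\mu e^F.\tag{2}$$

### 2.2 The self-avoiding walk tree

Let $u_1,\dots,u_k$ be the neighbors of $v$ in $H$, listed in one fixed order of $V$. Set $H_i=H-\{v,u_1,\dots,u_{i-1}\}$. The tree $\mathcal T(H,v)$ has root $(H,v)$ and subtrees $\mathcal T(H_i,u_i)$.

A node is thus a self-avoiding walk $\gamma=(x_0,\dots,x_\ell)$ from $v$, together with a remaining vertex set $H_\gamma$. Write $e(\gamma)=x_\ell$, and let $\gamma_j$ be the prefix of length $j$. Define
$$p_\gamma=p_{e(\gamma)}^{H_\gamma},\qquad y_\gamma=-\!\!\sum_{\gamma'\text{ child of }\gamma}\!\!\log(1-p_{\gamma'}),\qquad m_\gamma=\prod_{j=1}^\ell p_{\gamma_j},\qquad c_\gamma=\sum_{j<\ell}(1+y_{\gamma_j}).$$
Here $e^{-y_\gamma}$ is the probability under $\mu_{H_\gamma-e(\gamma)}$ that $e(\gamma)$ has no occupied neighbor. Hence
$$\frac{p_\gamma}{1-p_\gamma}=\lambda_{e(\gamma)}e^{-y_\gamma}\le4e^{-y_\gamma}.\tag{3}$$

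For $X=\sum_ua_u\sigma_u$, let $D_X(H,v)=\mathbb E_{\mu_H}[X\mid\sigma_v=1]-\mathbb E_{\mu_H}[X\mid\sigma_v=0]$. Deleting the $u_i$ one at a time gives $D_X(H,v)=a_v-\sum_ip_{u_i}^{H_i}D_X(H_i,u_i)$. Therefore
$$D_X(H,v)=\sum_{\gamma\in\mathcal T(H,v)}(-1)^{|\gamma|}m_\gamma\,a_{e(\gamma)}.\tag{4}$$

Set $r=\big((d-1)\log\frac d{d-1}\big)^{-1}>1$, $\eta=\delta/200$ and $\theta=e^{-\delta/10}$. Give a child $\gamma'$ of $\gamma$ the weight
$$k(\gamma')=\theta^{-1}e^{2\eta(1+y_\gamma)}p_\gamma p_{\gamma'},$$
and put $K_\gamma=\prod_{j=1}^\ell k(\gamma_j)$. Then
$$\sqrt{p_v^H}\;m_\gamma=\theta^{\ell/2}e^{-\eta c_\gamma}\sqrt{K_\gamma\,p_\gamma}.\tag{5}$$

**Lemma 5** (cf. [SSŠY17]). The weights $k_i$ of the children of any node satisfy
$$\sum_ik_i\le1,\qquad\sum_ik_i^r\le d^{1-2r}.\tag{6}$$

More generally, call weights on the self-avoiding walks of length $\ell$ from $v$ *admissible* if they are products of nonnegative step weights satisfying (6) at every prefix. Both conditions in (6) follow from $\sum_ik_i\le d^{-2}$.

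## 3 Ordering the vertices

This section turns the bound on $\rho(G)$ into a Schur test. Let $g(v)=\sum d^{-\ell}$, summed over all non-backtracking walks from $v$, where $\ell\ge0$ is the length. This is finite because $\rho(G)<d$. For an edge $uv$, let $\varphi(u,v)$ be the same sum over walks from $v$ that do not begin with a step to $u$. Then
$$g(v)=1+\frac1d\sum_{u\sim v}\varphi(v,u),\qquad g(v)=\varphi(u,v)+\frac{\varphi(v,u)}d.\tag{7}$$

Fix a total order $\prec$ along which $g$ is nondecreasing; "higher" refers to this order. Call a step $u\to v$ *steep* if $\varphi(u,v)<g(v)/2$.

**Lemma 6.**

1. Each vertex is entered by at most one steep step, and a step to a higher vertex is not steep.
2. Over the non-backtracking walks of length $\ell$ from $x$ that do not end with a steep step, the values of $g$ at the endpoints sum to at most $2d^\ell g(x)$.
3. At most $2d^\ell$ non-backtracking walks of length $\ell$ from $x$ end at their highest vertex. In particular, $x$ has at most $2d$ higher neighbors.
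4. At most $4(\ell+1)d^\ell$ non-backtracking walks of length $\ell$ join two given vertices.

*Proof.* If $u\to v$ is steep, then $\varphi(v,u)/d>g(v)/2$. By (7), this holds for at most one $u$. If $g(v)\ge g(u)$, subtracting the second identity in (7) at $u$ from the one at $v$ gives $\varphi(u,v)\ge\varphi(v,u)$. Hence $g(v)\le2\varphi(u,v)$, which proves part 1.

For $\ell\ge1$ we have $g(x)\ge d^{-\ell}\sum\varphi(x_{\ell-1},x_\ell)$, summed over all non-backtracking walks of length $\ell$ from $x$. This gives part 2, and parts 1 and 2 give part 3. For part 4, split the walk at a highest vertex and apply part 3 from both ends. ∎

**Lemma 7** (Schur test). There is a nonnegative matrix $T$, with column sums bounded in terms of $\delta$, that has the following property. Fix $v$, and for each $\ell$ take admissible weights $K_\gamma$ on the self-avoiding walks of length $\ell$ from $v$ inside $\{u:u\preceq v\}$. Then, for all $\xi\in\mathbb R^V$,
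$$\Big(\sum_\gamma\theta^{|\gamma|/2}\sqrt{K_\gamma}\,|\xi_{e(\gamma)}|\Big)^2\le\sum_uT(v,u)\,\xi_u^2.$$

*Proof.* Fix $\ell$. Remove from $\gamma$ its maximal suffix of steep steps, leaving a prefix $\gamma'$ of length $j$ that ends at $z$. Set
$$t_\gamma=d^{-j}\big(g(v)/g(z)\big)^{1-1/r}.$$

By (6), the weights of the extensions of $\gamma'$ sum to at most $K_{\gamma'}$. For each $j$, Hölder's inequality, (6) and Lemma 6(2) give
$$\sum_{\gamma'}K_{\gamma'}\,d^j\Big(\frac{g(z)}{g(v)}\Big)^{1-1/r}\le d^j\cdot d^{j(1/r-2)}\cdot(2d^j)^{1-1/r}\le2.$$
Thus $\sum_\gamma K_\gamma/t_\gamma\le2(\ell+1)$.

Now fix the endpoint $u$ and the length $j$, and let $v$ vary. By Lemma 6(1), the steep suffix is unique, so $z$ is determined. The reversal of $\gamma'$ ends at its highest vertex, and $t_\gamma\le d^{-j}g(v)/g(z)$. By Lemma 6(2), these $t_\gamma$ sum to at most $2$.

Put $T_\ell(v,u)=2(\ell+1)\sum_{\gamma:v\to u}t_\gamma$. Its column sums are at most $4(\ell+1)^2$, and Cauchy–Schwarz gives
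$$\Big(\sum_{|\gamma|=\ell}\sqrt{K_\gamma}\,|\xi_{e(\gamma)}|\Big)^2\le\sum_uT_\ell(v,u)\xi_u^2.$$
Applying Cauchy–Schwarz over $\ell$ proves the lemma with $T=(1-\sqrt\theta)^{-1}\sum_\ell\theta^{\ell/2}T_\ell$. ∎

We write $T(v,U)=\sum_{u\in U}T(v,u)$. We also need to know that a long path spends little time near any one vertex.

**Lemma 8.** Let $\varepsilon(\cdot)\ge0$ be nonincreasing with limit $0$, and let $\zeta>0$. There is a constant $A$, depending only on $\varepsilon$, $\zeta$ and an upper bound on $d$, such that every vertex $u$ and self-avoiding walk $(x_0,\dots,x_\ell)$ satisfy
$$\sum_j\varepsilon(\operatorname{dist}(x_j,u))\le\zeta\ell+A.$$

*Proof.* Fix integers $R,k$, and take a breadth-first tree of the ball of radius $R+k$ around $u$. Distinct non-tree edges of this ball give distinct non-backtracking walks from $u$ to $u$, of length at most $2(R+k)+1$. By Lemma 6(4), their number is at most some $A'=A'(d,R,k)$.

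Cut the walk into blocks of $k$ consecutive vertices. A block that comes within distance $R$ of $u$ lies in the ball. All but $A'$ of these blocks are paths in the tree, and such a path has at most $2R+1$ vertices of depth at most $R$. So at most $(2R+1)(\ell/k+1)+kA'$ of the $x_j$ are within distance $R$ of $u$. Choose $R$ with $\varepsilon(R)\le\zeta/2$, and then choose $k$ large. ∎

## 4 Spectral and entropic independence

The goal of this section is the following theorem.

**Theorem 9.** Every distribution $\nu$ on independent sets, with marginals $q_v$, satisfies
$$\sum_v\psi(q_v,p_v)\le C\,D(\nu\|\mu).$$

We reveal spins from the highest vertex to the lowest. Let $H(v)$ be the set of vertices $u\preceq v$ with no occupied neighbor higher than $v$. Given the spins higher than $v$, the remaining spins have law $\mu_{H(v)}$. Put $P_v=p_v^{H(v)}$.

For every $H\ni u$ we have
$$5^{-1}e^{-8\Delta/d}\lambda_u\le p_u^H\le\lambda_u.\tag{8}$$
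This makes Lemmas 11 and 13 immediate when $\kappa=\Delta/d$. In their proofs we may therefore let constants depend on $d$.

### 4.1 Deleting vertices along a path

**Lemma 10.** There is a nonincreasing function $\varepsilon$ with limit $0$, depending only on $\delta$ and an upper bound on $d$, such that the following holds. Let $x\in V$, let $N[x]$ be its closed neighborhood, and let $S\subseteq N[x]\cap H$, with $x\in S$ if $x\in H$. For $u\in H-S$ and $c=-\log\mu_H(S\text{ empty})$,
$$\log\big(p_u^{H-S}/p_u^H\big)\le\sqrt c\;\varepsilon(\operatorname{dist}(x,u)).$$

*Proof.* List $S$ as $s_1,s_2,\dots$, starting with $x$ if $x\in S$. Let $\alpha_i$ be the marginal of $s_i$ in $H-\{s_1,\dots,s_{i-1}\}$. Let $\alpha_i(t)$ be its marginal after also deleting $u$ and multiplying the fugacities on $N(u)$ by $t\in[0,1]$. Then $\alpha_i$ lies between $\alpha_i(0)$ and $\alpha_i(1)$, and $\sum_i\alpha_i\le c$. By Bayes' rule,
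$$\log\frac{p_u^{H-S}}{p_u^H}=\sum_i\log\frac{1-\alpha_i(0)}{1-\alpha_i}\le5\sum_i(\alpha_i-\alpha_i(0))_+\le10\sqrt c\,\Big(\sum_i\big(\sqrt{\alpha_i(1)}-\sqrt{\alpha_i(0)}\big)^2\Big)^{1/2}.$$

The quantity $t\alpha_i'(t)$ is the covariance of $\sigma_{s_i}$ with $\sum_{z\sim u}\sigma_z$. Apply (4) and (5), noting that $p_\gamma\le4t$ when $e(\gamma)\in N(u)$. Hölder's inequality and (6) then give
$$\Big|\frac{\mathrm d}{\mathrm dt}\sqrt{\alpha_i(t)}\Big|\le t^{-1/2}\sum_{e(\gamma)\in N(u)}\theta^{|\gamma|/2}\sqrt{K_\gamma}\le t^{-1/2}\sum_\ell\theta^{\ell/2}\big(N_{i,\ell}/d^\ell\big)^{1-1/(2r)}.$$
Here $N_{i,\ell}$ counts the nodes of length $\ell$ in the tree of $s_i$ that end in $N(u)$.

Append $u$ to each counted walk, and prepend $x$ if $s_i\ne x$. This produces distinct self-avoiding walks from $x$ to $u$. By Lemma 6(4), $\sum_iN_{i,\ell}\le8(\ell+3)d^{\ell+2}$, and this sum vanishes if $\ell<\operatorname{dist}(x,u)-2$.

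Integrate in $t$ and take the $\ell_2$ norm over $i$, using $2-1/r\ge1$. The lemma follows with
$$\varepsilon(k)=160d^2\sum_{\ell\ge\max\{0,k-2\}}(\ell+3)\theta^{\ell/2}.\qquad∎$$

**Lemma 11.** For each $\zeta>0$ there is $M=M(\zeta,\delta,\kappa)\ge1$ such that every non-root node $\gamma\in\mathcal T(H,v)$ satisfies
$$p_\gamma\le Me^{\zeta c_\gamma}\,p_{e(\gamma)}^{H-v}.$$

*Proof.* Let $u=e(\gamma)$. Pass from $H-v$ to $H_{\gamma_1},H_{\gamma_2},\dots,H_\gamma$ in turn. Step $j$, for $0\le j<\ell$, deletes a subset of $N[x_j]$ to which Lemma 10 applies, with $c\le2(1+y_{\gamma_j})$. It therefore raises the logarithm of the marginal of $u$ by at most
$$\frac\zeta2(1+y_{\gamma_j})+\frac{\varepsilon(\operatorname{dist}(x_j,u))^2}\zeta.$$
By Lemma 8, the second terms sum to at most $\zeta\ell/2$ plus a constant. Finally, $\ell\le c_\gamma$. ∎

### 4.2 The covariance bound

**Proposition 12.** For all $a\in\mathbb R^V$, we have $\operatorname{Var}_\mu\big(\sum_ua_u\sigma_u\big)\le C\sum_up_ua_u^2$.

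*Proof.* Let $X=\sum_ua_u\sigma_u$. Revealing spins in order gives
$$\operatorname{Var}X\le\sum_v\mathbb E\big[P_v\,D_X(H(v),v)^2\big],$$
where terms with $v\notin H(v)$ are zero. Combine (4), (5), (1) and Lemma 11 with $\zeta=\eta$. Then apply Lemma 7 with $\xi_u=a_u(p_u^{H(v)})^{1/2}$ to get
$$P_v\,D_X(H(v),v)^2\le5M\sum_uT(v,u)\,a_u^2\,p_u^{H(v)}.$$
Now use $\mathbb E\,p_u^{H(v)}\le p_u$ and the bound on the column sums of $T$. ∎

### 4.3 Products of conditional marginals

**Lemma 13.** There is $C_1=C_1(\delta,\kappa)\ge1$ such that, for every $W\subseteq V$,
$$\mathbb E_\mu\prod_{u\in W}P_u\le C_1^{|W|}\prod_{u\in W}p_u.$$

*Proof.* Let $Z_u$ be the set of higher neighbors of $u$, so $|Z_u|\le2d$. Put $\pi_u(H)=p_u^{H-Z_u}$ and
$$\Phi_v=\prod_{u\in W,\,u\succ v}P_u\prod_{u\in W,\,u\preceq v}\pi_u(H(v)).$$
Note that $\pi_v(H(v))=P_v$. At the highest vertex, $\Phi$ is at most $\prod_{u\in W}5^{2d}p_u$ by (1). At the lowest, it equals $\prod_{u\in W}P_u$.

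We show that revealing $\sigma_v$ multiplies $\Phi$, in conditional expectation, by at most
$$\exp\Big(C\sum_{u\in W}T(v,Z_u\cup\{u\})\Big).\tag{9}$$
The product of (9) over all $v$ is at most $e^{C|W|}$, so this proves the lemma.

Fix $H=H(v)$. We may assume $v\in H$ and $\Phi_v>0$. Let $p$ and $y$ be the values of $p_\gamma$ and $y_\gamma$ at the root of $\mathcal T(H,v)$. If $u\in W$ is a lower neighbor of $v$, its factor is unchanged or becomes zero. So it suffices to consider
$$U=\{u\in W:u\prec v,\ u\not\sim v\}.$$
For $u\in U$, set
$$L_u=\log\frac{\pi_u(H-N[v])}{\pi_u(H-v)},\qquad p^u=p_v^{H-Z_u}.$$
We have $\pi_u(H)=(1-p^u)\pi_u(H-v)+p^u\pi_u(H-N[v])$. By concavity of the logarithm, $\log\pi_u$ therefore increases by at most $L_u(\sigma_v-p^u)$.

*Bounding $L_u$.* Use a superscript $u$ for quantities in $\mathcal T(H-Z_u,v)$. Every walk $\gamma$ of this tree also belongs to $\mathcal T(H,v)$, and $H^u_\gamma=H_\gamma-Z_u$.

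Starting from $H-Z_u-v$, delete the neighbors $u_i$ of $v$ one at a time. Let $a_i$ be the marginal of $u$ after $i$ deletions. By (1) and (4),
$$\Big|\log\frac{a_i}{a_{i-1}}\Big|\le\frac{5|a_i-a_{i-1}|}{a_i}\le\frac5{a_i}\sum_{\gamma=(v,u_i,\dots,u)}\ \prod_{j=1}^\ell p^u_{\gamma_j}.$$
Each of these walks has length $\ell\ge2$ and enters $u$ from a lower vertex. Put $c'_\gamma=\sum_{j=1}^{\ell-1}(1+y_{\gamma_j})$. We make two comparisons.

- Any conditioning on empty vertices leaves $Z_u$ empty with probability at least $5^{-2d}$, so $y^u_{\gamma_j}\le y_{\gamma_j}+4d$. Lemma 11 in the subtree of $u_i$, with $\zeta=\eta/(2+8d)$, gives $p^u_\gamma\le Ce^{\eta c'_\gamma/2}a_i$.
- Delete the vertices $z\in Z_u$ one at a time, using Lemma 10 with $S=\{z\}$. Lemma 8 then gives $\prod_{j=1}^{\ell-1}p^u_{\gamma_j}\le Ce^{\eta c'_\gamma/2}\prod_{j=1}^{\ell-1}p_{\gamma_j}$.

So $\gamma$ contributes to $|L_u|$ at most a constant times
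$$e^{\eta c'_\gamma}\prod_{j=1}^{\ell-1}p_{\gamma_j}=\sqrt{p_{\gamma_1}}\cdot\prod_{j=2}^{\ell-1}\sqrt{\theta\,k(\gamma_j)}\cdot e^{\eta(1+y_{\gamma_{\ell-1}})}\sqrt{p_{\gamma_{\ell-1}}}.$$
The last factor is at most $3$ by (3).

Give the first step weight $p_{\gamma_1}/(d^2(1+y))$ and the middle steps their weights $k(\gamma_j)$. Give the last step weight $1/(2d^3)$ if it goes to a higher vertex, and $0$ otherwise. These weights are admissible by Lemmas 5 and 6(3). Applying Lemma 7 to the indicator of any $U'\subseteq U$ yields
$$\sum_{u\in U'}|L_u|\le C\sqrt{(1+y)\,T(v,U')}.\tag{10}$$

*Bounding $p^u-p$.* For $v\in H'\subseteq H$ and $z\in H'-v$, equations (4), (5) and Lemma 7 give
$$|p_v^{H'-z}-p_v^{H'}|=\frac{|\operatorname{Cov}_{\mu_{H'}}(\sigma_v,\sigma_z)|}{1-p_z^{H'}}\le5\sqrt{p_v^{H'}\,T(v,z)}.$$
Deleting $Z_u$ one vertex at a time and using (1), we get $|p^u-p|\le C\sqrt{p\,T(v,Z_u)}$. Since $p(1+y)\le4$, applying (10) to singletons gives
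$$\sum_{u\in U}|L_u|\,|p^u-p|\le C\sum_{u\in W}T(v,Z_u\cup\{u\}).\tag{11}$$

*Conclusion.* Let $L=\sum_{u\in U}L_u$. By (10), $|L|\le b\sqrt{1+y}$ with $b^2=C\,T(v,W)$. If $b\ge\frac12\sqrt{1+y}$, then $|L|\le2b^2$. Otherwise $|L|\le(1+y)/2$, and (3) gives
$$\log\mathbb E\,e^{L(\sigma_v-p)}\le p(e^L-1-L)\le\tfrac12pL^2e^{|L|}\le4b^2.$$
In both cases $\mathbb E\,e^{L(\sigma_v-p)}\le e^{4b^2}$. Together with (11), this proves (9). ∎

### 4.4 Proof of Theorem 9

Write $D=D(\nu\|\mu)$, $A=e^2C_1^2$ and $U=\{u:q_u\ge Ap_u\}$.

For $u\in U$, let $h_u=\log(q_u/(C_1p_u))$. By successive conditioning,
$$\mathbb E_\mu\prod_{u\in U}\frac{e^{h_u\sigma_u}}{1+P_u(e^{h_u}-1)}=1.$$
Apply (2) twice, then expand the product and use Lemma 13:
$$\sum_{u\in U}h_uq_u\le D+\mathbb E_\nu\sum_{u\in U}\log(1+P_ue^{h_u})\le2D+\log\mathbb E_\mu\prod_{u\in U}(1+P_ue^{h_u})\le2D+\sum_{u\in U}q_u.$$
Since $h_u-1\ge\frac12\log(q_u/p_u)$, we obtain $\sum_{u\in U}\psi(q_u,p_u)\le4D$.

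For $u\notin U$, put $a_u=q_u/p_u-1$, and put $a_u=0$ on $U$. Then $|a_u|\le A$. Let $X=\sum_ua_u\sigma_u$, and tilt $\mu$ by $e^{sX}$. For $0\le s\le\delta/(2A)$, the tilted fugacities are at most $(1-\delta/2)\lambda_c(d)$. Proposition 12 thus applies to the tilted measures, with some constant $C_0$.

Let $Q(s)$ be the tilted expectation of $\sum_ua_u^2\sigma_u$. Its derivative is a covariance, so Cauchy–Schwarz gives $Q'\le C_0AQ$. Take $s=A^{-1}\min\{\delta/2,\,1/(3C_0)\}$. Then $Q\le eQ(0)$ on $[0,s]$, and the tilted variance of $X$ is at most $eC_0Q(0)$ there. By (2),
$$D\ge sQ(0)-\tfrac e2C_0s^2Q(0)\ge\tfrac s2Q(0).$$
Finally, $\sum_{u\notin U}\psi(q_u,p_u)\le\sum_up_ua_u^2=Q(0)$. ∎

## 5 Weighted tensorization of entropy

**Theorem 14.** For all $f\ge0$,
$$\operatorname{Ent}_\mu f\le C\sum_vw_v\operatorname{Ent}_vf,\qquad\operatorname{Var}_\mu f\le C\sum_v\operatorname{Var}_vf.$$

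The weights cannot be dropped from the entropy inequality. On a star, the indicator that the center is occupied forces an unweighted constant of order $\Delta$ at fixed fugacity.

By continuity we may assume $f>0$. We first treat small fugacities.

### 5.1 Small fugacity

**Lemma 15.** There is an absolute constant $C_2\ge3$ with the following property. Let $0<\lambda\le1/2$, $0<\pi\le1$, and $a,b,c>0$ with $a\ge\pi c$. Put $B(c,b)=\min_z[\psi(c,z)+\lambda\psi(b,z)]$. Then
$$\min_z\,[\psi(a,z)+\lambda\pi\,\psi(b,z)]\le C_2\Big(1+\log\frac1\pi\Big)\pi B(c,b)+C_2\lambda\pi\,\psi(c,a).$$

**Proposition 16.** If every $\lambda_v\le1/(2C_2d)$, then Theorem 14 holds with constant $4C_2$.

*Proof.* Let $\mathcal Z_H$ be the partition function of $H$. For a positive function $f$ on the independent sets of $H$, define
$$I(H,v)=\mathcal Z_H\operatorname{Ent}_{\mu_H}\big(\mathbb E[f\mid\sigma_v]\big),\qquad\mathcal E_v(H)=\mathcal Z_H\,\mathbb E_{\mu_H}\big[\operatorname{Ent}(f\mid\sigma_{H-v})\big].$$
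The quantity $\mathcal E_v(H)$ is a sum of nonnegative terms indexed by the independent sets of $H-N[v]$. Hence it can only decrease when $H$ shrinks and $f$ is restricted.

Let $a,b,c$ be the means of $f$ given, respectively, that $v$ is empty, that $v$ is occupied, and that $N[v]$ is empty. Let $\pi=\mu_{H-v}(N(v)\text{ empty})$. Then $a\ge\pi c$ and $\log(1/\pi)\le\deg(v)/d$. With $\lambda=\lambda_v$ in $B$, we have
$$\frac{I(H,v)}{\mathcal Z_{H-v}}=\min_z[\psi(a,z)+\lambda_v\pi\psi(b,z)],\qquad\pi B(c,b)\le\frac{\mathcal E_v(H)}{\mathcal Z_{H-v}},\qquad\pi\psi(c,a)\le\sum_i\frac{I(H_i,u_i)}{\mathcal Z_{H-v}}.$$
The second relation is convexity of $B$. For the third, partition configurations by the first occupied neighbor of $v$. By the chain rule, the right side is the entropy under $\mu_{H-v}$ of the conditional mean of $f$ on this partition. The left side is the contribution of the part with no occupied neighbor.

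Lemma 15 now gives
$$I(H,v)\le C_2w_v\,\mathcal E_v(H)+\frac1{2d}\sum_iI(H_i,u_i).$$
Iterating,
$$I(H,v)\le C_2\sum_{\gamma\in\mathcal T(H,v)}(2d)^{-|\gamma|}\,w_{e(\gamma)}\,\mathcal E_{e(\gamma)}(H).$$

By the chain rule, $\operatorname{Ent}_\mu f=\sum_v\mathbb E[I(H(v),v)/\mathcal Z_{H(v)}]$, where the revealed spins are fixed in $f$. Every walk that arises starts at its highest vertex. By Lemma 6(3), at most $2d^\ell$ such walks of length $\ell$ end at a given vertex. Summing over $\ell$ proves the entropy bound.

For variance, replace $\psi(x,z)$ by $(x-z)^2$ throughout. The analogue of Lemma 15 then holds without the logarithm, because $(b-a)^2\le2(b-c)^2+2(c-a)^2$. So no weights are needed. ∎

### 5.2 Proof of Theorem 14

This is the localization argument of [CE22]. Assume $\mathbb E_\mu f=1$ and put $\nu=f\mu$. Form $Y_t\subseteq\sigma$ by keeping each occupied vertex independently with probability $1-t$. Let $\mu_t,\nu_t$ be the laws of $Y_t$ under $\mu,\nu$, and let $\mu^Y,\nu^Y$ be the posterior laws of $\sigma\setminus Y$. Then $\mu^Y$ is the hardcore model on $V-N[Y]$ with fugacities $t\lambda_v$. Define
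$$F(t)=\mathbb E_\mu\operatorname{Ent}(f\mid Y_t)=D(\nu\|\mu)-D(\nu_t\|\mu_t)=\mathbb E_{Y\sim\nu_t}D(\nu^Y\|\mu^Y).$$

As $t$ increases, each element of $Y_t$ is removed at rate $1/(1-t)$, under either law. If $p_v^Y$ and $q_v^Y$ denote the posterior marginals, then
$$\frac{\mu_t(Y\cup\{v\})}{1-t}=\frac{\mu_t(Y)\,p_v^Y}t,$$
and likewise for $\nu_t$ and $q_v^Y$. Differentiating $D(\nu_t\|\mu_t)$ and applying Theorem 9 gives
$$tF'(t)=\mathbb E_{Y\sim\nu_t}\sum_v\psi(q_v^Y,p_v^Y)\le CF(t).$$
With $t_0=1/(16C_2)$, it follows that $\operatorname{Ent}f=F(1)\le t_0^{-C}F(t_0)$. Expanding this inequality to second order around the constant function gives $\operatorname{Var}f\le t_0^{-C}\,\mathbb E\operatorname{Var}(f\mid Y_{t_0})$.

Since $\lambda_v\le8/d$, Proposition 16 applies to every posterior at time $t_0$. Further conditioning decreases expected entropy, so
$$\mathbb E\operatorname{Ent}(f\mid\sigma_{V-v},Y_{t_0})\le\operatorname{Ent}_vf.$$
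The same holds for variance, and both claims follow. ∎

## 6 Sampling in the hardcore model

Let $\Pi_v$ denote resampling at $v$, an orthogonal projection on $L^2(\mu)$. Each chain has the form $P=\sum_v\omega_v\Pi_v$. Lemma 6(3) gives $|E|\le2dn$, so $\sum_vw_v\le5n$. Theorem 14 therefore implies
$$\operatorname{Ent}f\le\Lambda\sum_v\omega_v\operatorname{Ent}_vf,\tag{12}$$
with $\Lambda=Cn$ for the weighted chain and $\Lambda=C(1+\Delta/d)n$ for the standard chain.

### 6.1 Mixing times

*Proof of Theorems 1 and 2.* We have $\operatorname{Ent}(\Pi_vf)=\operatorname{Ent}f-\operatorname{Ent}_vf$. By convexity and (12), each step contracts relative entropy by a factor $1-1/\Lambda$.

After $\lceil5n\log(2n/\epsilon)\rceil$ steps, every vertex has been updated with probability at least $1-\epsilon/2$. Condition on such a sequence of update locations. A vertex can be occupied only if the coin of its last update succeeded, so each state $\sigma$ has probability at most $\lambda^{|\sigma|}$. The relative entropy is then at most $\log\mathcal Z_V\le n\log5$.

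Pinsker's inequality finishes the proof after $O(\Lambda\log(n/\epsilon))$ more steps. The bound on the relaxation time is the variance inequality in Theorem 14. ∎

### 6.2 Pointwise convergence

*Proof of Theorem 3.* We run Gross's argument [Gro75] with a constant that depends on the exponent. Put $L=\log(20/\lambda)$. Nonzero single-site conditional probabilities are at least $e^{-L}$. So $f\le e^L\Pi_vf$ for $f\ge0$, and $\min_\sigma\mu(\sigma)\ge e^{-nL}$.

For $q>1$ and $0\le x\le e^L$,
$$\psi(x^q,1)\le q\Big(L+\frac1{q-1}\Big)\big(x^q-1-q(x-1)\big).$$
To see this, compare derivatives starting from $x=1$, using $s\log s/(s-1)\le1+\log_+s$ with $s=x^{q-1}$.

Apply this with $x=f/\Pi_vf$, multiply by $(\Pi_vf)^q$, and average. Convexity gives $\mathbb E[f^q-(\Pi_vf)^q]\le q\langle f^{q-1},f-\Pi_vf\rangle$. With (12), we get
$$\operatorname{Ent}(f^q)\le\Lambda q^2\Big(L+\frac1{q-1}\Big)\langle f^{q-1},(I-P)f\rangle.$$

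Let $f_0$ be the density of a point mass and let $f_s=e^{-s(I-P)}f_0$. Then
$$\frac{\mathrm d}{\mathrm ds}\log\|f_s\|_{q(s)}=\frac{q'q^{-2}\operatorname{Ent}(f_s^q)-\langle f_s^{q-1},(I-P)f_s\rangle}{\mathbb Ef_s^q}.$$
This is nonpositive when $1/q'=\Lambda(L+1/(q-1))$. Start from $q(0)=1+\epsilon/(4nL)$, for which $\|f_0\|_{q(0)}\le e^{\epsilon/4}$. The exponent reaches $2$ by time $s_*=\Lambda(L+\log(4nL/\epsilon))$, so $\|f_{s_*}-1\|_2^2\le\epsilon$.

The spectrum of $P$ lies in $[0,1]$, so $\|P^mf_0-1\|_2^2\le\epsilon$ for all integers $m\ge s_*$. Reversibility and Cauchy–Schwarz give the pointwise bound for $t\ge2\lceil s_*\rceil$. ∎

### 6.3 Running time and random graphs

In time $O(n+|E|)$, orient $G$ by a degeneracy order and build an alias table for the weights $w_v$. Out-degrees are at most $2d$ by Lemma 6(3). Start from the empty set, and store at each vertex its number of occupied in-neighbors.

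Testing or flipping a vertex now costs $O(d)$. A test or insertion is needed only when the update coin succeeds, which has probability at most $8/d$. Each removal can be charged to an earlier insertion. The sampler therefore takes expected time $O(|E|)+Cn\log(n/\epsilon)$.

*Proof of Corollary 4.* For fixed $d>1$, with high probability $\rho(G(n,d/n))=d+o(1)$ [BLM18]. Also $|E|=O(n)$ and $\Delta=O(\log n/\log\log n)$ with high probability. Apply Theorems 1 and 2 with a fixed $d'>d$ satisfying $\lambda<\lambda_c(d')$. ∎

## A Deferred proofs from Sections 2 and 5

*Proof of Lemma 5.* Let $p,y$ belong to the node, and let $p_i$ be the marginals of its children. Put $x_*=\log\frac d{d-1}$ and $R(y)=\lambda_c(d)/(e^y+\lambda_c(d))$.

The logarithmic derivative of $t^r/(-\log(1-t))$ changes sign once, from positive to negative, at $t=1/d$. Hence $\sum_ip_i^r\le y\,d^{-r}/x_*$. Also $\sum_ip_i\le y$.

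The function $yR(y)^r$ is log-concave and is stationary at $y=dx_*$, where $R=1/d$. Thus $yR(y)^r\le d^{1-r}x_*$. Moreover, $yR(y)\le4y/(e^y+4)\le1$.

By (3) and $\lambda_c(d)\le4$, we have $p\le(1-\delta/5)R(y)$. Since $-(\log R)'=1-R\ge1/5$, we also have $e^{2\eta y}R(y)\le R(y')$, where $y'=(1-\delta/20)y$. Finally, $\theta^{-1}e^{2\eta}(1-\delta/5)\le1-\delta/20$. Therefore $k_i\le(1-\delta/20)R(y')p_i$, and
$$\sum_ik_i\le y'R(y')\le1,\qquad\sum_ik_i^r\le y'R(y')^r\,d^{-r}/x_*\le d^{1-2r}.\qquad∎$$

*Proof of Lemma 15.* We use the elementary bounds
$$(\sqrt x-\sqrt z)^2\le\psi(x,z)\le\big(2+\log_+(x/z)\big)(\sqrt x-\sqrt z)^2.$$
The lower bound gives $B:=B(c,b)\ge\frac23\lambda(\sqrt b-\sqrt c)^2$. There are three cases.

If $b\le4a$, take $z=a$. Then
$$\psi(b,a)\le4(\sqrt b-\sqrt a)^2\le12B/\lambda+8\psi(c,a).$$

If $4a<b\le2c$, again take $z=a$. Then $\psi(b,a)\le\psi(2c,a)=O(\psi(c,a))$, because $\psi(2t,1)/\psi(t,1)$ is bounded for $t\ge2$.

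Otherwise $b>4a$ and $b>2c$, so $\lambda b=O(B)$. Take $z=a+\lambda\pi b$, and let $z_0=(c+\lambda b)/(1+\lambda)$ be the minimizer in $B$. Then $\pi z_0\le z\le b$, and consequently
$$\psi(a,z)\le\lambda\pi b,\qquad\psi(b,z)\le b\log\frac bz\le\psi(b,z_0)+b+b\log\frac1\pi.$$
Since $\lambda\psi(b,z_0)\le B$, the claimed bound follows. ∎
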